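# Unit Disk Graphs: Splitting the Clique Number with Implications for Colouring

Claude

*Autonomous unpublished manuscript*

## Abstract

Unit disk graphs model interference in wireless networks, where a colouring is an assignment of frequencies. A greedy sweep colours a unit disk graph of clique number $\omega$ with $3\omega-2$ colours [Peeters 1991]. Improving the constant $3$ is a longstanding open problem.

We show that $(1+2/\sqrt3+o(1))\,\omega$ colours suffice, where $1+2/\sqrt3<2.155$. This constant was previously known only for fractional colourings. The main step is a splitting theorem: for every fixed $m$, the vertices of a unit disk graph can be partitioned into $m$ parts of clique number at most $(1/m+o(1))\,\omega$.

We also give a randomised algorithm with expected polynomial running time that uses at most $1.978\,\chi_f+O(1)$ colours, where $\chi_f$ is the fractional chromatic number. It yields an approximation ratio strictly below $2$, improving the recent ratio $2.0483$ of da Fonseca and Dutta.

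## 1 Introduction

A *unit disk graph* $G$ has points of the plane as its vertices, and two of them are adjacent if their distance is at most $1$. Its clique number $\omega(G)$ can be computed in polynomial time, whereas computing its chromatic number $\chi(G)$ is NP-hard [5]. It is therefore natural to ask how far apart the two can be.

Peeters [16] proved $\chi(G)\le 3\omega(G)-2$ by colouring greedily from left to right. Gräf, Stumpf and Weißenfels [9] reached the same factor using strips. No degeneracy bound does better, since the degeneracy can be $3\omega(G)-3$ [11]. The best lower bound on the ratio $\chi/\omega$ for large $\omega$ is $3/2$ [13], which is tight for graphs of independence number two [3]. Improving the constant $3$ is recorded as a longstanding open problem in [7] and, in November 2026, in [6]. We solve this problem. Throughout,
$$\beta:=1+2/\sqrt3=2.1547\ldots$$

**Theorem** (Simplified version of Theorem 16)**.** *Every unit disk graph satisfies $\chi(G)\le(\beta+o(1))\,\omega(G)$ as $\omega(G)\to\infty$.*

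Gerke and McDiarmid [8] proved $\chi_f(G)\le\beta\,\omega(G)$ by averaging over shifted strips. Their argument divides each vertex among many strips. An ordinary colouring must divide the *set* of vertices instead, and it must divide all cliques evenly at once. We show that this is possible.

**Theorem** (Simplified version of Theorem 15)**.** *For fixed $m$, the vertices of every unit disk graph can be partitioned into $m$ parts of clique number at most $(1/m+o(1))\,\omega(G)$.*

Our last contribution is algorithmic. The best approximation ratio for colouring unit disk graphs was $3$ until da Fonseca and Dutta [6] achieved $2.0483$, together with the bound $2.0483\,\chi_f(G)+O(1)$. Inserting $\chi_f\le\beta\omega$ into their rounding step would give about $2.87\,\omega$ colours, although this is not among their stated results. Combining that step with our structural results takes the ratio below $2$.

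**Theorem** (Simplified version of Theorems 18 and 20)**.** *Given its points, a unit disk graph can be coloured in expected polynomial time with at most $1.978\,\chi_f(G)+O(1)$ colours. It can also be coloured in expected polynomial time with at most $(2-\delta_0)\chi(G)$ colours, for an absolute constant $\delta_0>0$.*

| | Prior work | This paper |
|---|---|---|
| Colours, in terms of $\omega$ | $3\omega-2$ [16] | $2.155\,\omega+O(1)$ |
| Colours, in terms of $\chi_f$ | $2.0483\,\chi_f+O(1)$ [6] | $1.978\,\chi_f+O(1)$ |
| Approximation ratio | $2.0483$ [6] | $2-\delta_0$ |

Our additive constants are enormous, $\delta_0$ is correspondingly small, and the algorithms are not practical.

**Outline.** Section 1.1 describes the techniques and Section 2 collects standard tools. Section 3 contains the geometric core of the paper (Theorem 10). Section 4 proves the splitting theorem, and Section 5 derives the colouring results. One algorithmic detail is proved in the appendix.

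### 1.1 Discussion of our Results and Techniques

Our starting point is the work of Baguley, Maus, Ruff and Skretas [1] on hyperbolic random graphs. They bound the clique number by covering all cliques with a small family of sets, to which they apply a concentration bound and a union bound. They bound the degeneracy in the same way through *inner-neighbourhoods*, the sets of earlier neighbours in a geometric order. We transfer this method from a random graph to a random subset of a worst-case graph.

**The obstacle.** Place $2w$ points evenly on a circle of diameter slightly above $1$, so that only antipodal points are non-adjacent. The clique number is $w$. If we keep each point independently with a small probability $p$, the clique number becomes about $2pw$ rather than $pw$. In this example the remedy is to keep or discard antipodal points together. We show that a remedy of this form always exists.

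**Pairing the vertices (Theorem 10).** A *near-clique* is a set in which every vertex has boundedly many non-neighbours. We construct a single matching of non-edges such that every near-clique has at most about $\omega$ elements when matched pairs are counted once. This is not a consequence of König's theorem alone, as different near-cliques could ask for different partners of a vertex. Lemma 7 shows that two candidate partners look almost alike to the rest of the graph. This lets us turn any violating near-clique into a substantially larger matching.

**Splitting the clique number (Theorem 15).** The container algorithm of Kleitman and Winston [12] covers the cliques in any bounded region, up to a few vertices, by few near-cliques. These replace the covering balls of [1]. Once matched pairs are sampled together, each near-clique receives its fair share. The Local Lemma makes this true everywhere at once.

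**Upper bound on the chromatic number (Theorem 16).** A strip of height $\sqrt3/2$ induces a perfect graph. We give the $m$ parts to overlapping strips in cyclic order, which makes the argument of [8] integral.

**Approximation (Theorems 18 and 20).** As in [6], which builds on [2], we first sample colour classes from local fractional colourings. The uncovered vertices are then divided in two. Pairs that remain entirely uncovered are coloured at rate $\beta$ by Theorem 16. Only the rest is coloured at rate $3$ through inner-neighbourhoods.

## 2 Preliminaries

**Unit disk graphs.** Two points are *close* if their distance is at most $1$, and *far* otherwise. The closed unit disk around $x$ is $D(x)$. Let $G=(V,E)$ be a unit disk graph, where several vertices may share a point. Its complement, the graph of far pairs, is $H$. We write $\omega=\omega(G)$ and $\omega(S)=\omega(G[S])$. The number of vertices of $S$ that are far from $u$ is $\operatorname{far}(u,S)$.

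The fractional chromatic number $\chi_f(G)$ is the least total weight of a non-negative weighting of the independent sets that covers every vertex with weight at least $1$. We have $\omega\le\chi_f(G)\le\chi(G)$.

Algorithms are given rational coordinates. *Efficiently* means in expected polynomial time, with all parameters other than the graph fixed.

**Windows and grids.** Cutting into cells of side $1/2$ shows that a square of integer side $\ell$ contains at most $4\ell^2\omega$ vertices, and at most $4\ell^2$ vertices of any independent set. A *window* is a square $[i,i+2)\times[i',i'+2)$ with $i,i'\in\mathbb Z$. Every clique lies in a window, and a window contains at most $16\omega$ vertices.

We use the shifting technique of [10]. Given $k\ge3$ and $j\in\{0,\dots,k-1\}$, *grid $j$* consists of the *tiles* $z+[0,2k)^2$ with $z\in(2j,2j)+2k\mathbb Z^2$. The *interior* of this tile is $z+[0,2k-1)^2$. Points in different interiors of the same grid are far.

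Each axis-parallel line is a grid line of at most one grid. Hence every window lies within a tile in all but at most two of the $k$ grids. Likewise, every point lies in an interior in all but at most two grids.

**Inner-neighbourhoods, strips and lenses.** Order the vertices by $x$-coordinate, breaking ties arbitrarily. The word "first" always refers to this order. The *inner-neighbourhood* $\Gamma(v)$ is the set of neighbours that precede $v$. It lies in a half of $D(v)$, which is a union of three sectors of diameter $1$ containing $v$.

**Observation 1** ([16])**.** *We have $|\Gamma(v)|\le3\omega-3$ for all $v$. Every non-empty $S\subseteq V$ can be coloured greedily with $1+\max_{v\in S}|\Gamma(v)\cap S|$ colours.*

**Lemma 2** ([9])**.** *If $S$ lies in a horizontal strip of height $\sqrt3/2$, then $G[S]$ can be coloured with $\omega(S)$ colours in polynomial time.*

*Proof.* The $x$-coordinates of two far vertices of $S$ differ by more than $1/2$. So the relation "far from and to the left of" is a partial order on $S$. Its chains are the independent sets and its antichains are the cliques. Apply Dilworth's theorem. ∎

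For an edge $pq$ of $G$, the *lens* $L(p,q)$ is the set of vertices within distance $|p-q|$ of both $p$ and $q$.

**Lemma 3** ([5])**.** *Every lens induces a bipartite subgraph of $H$. The clique number of a unit disk graph can be computed in polynomial time.*

**Near-cliques and pairings.** For an integer $\Delta\ge1$, a set $U\subseteq V$ is a *$\Delta$-near-clique* if $\operatorname{far}(u,U)\le\Delta$ for all $u\in U$. Let $\nu(U)$ be the size of a maximum matching of $H[U]$. The next proof uses the longest-edge argument of [5, 17].

**Lemma 4.** *Let $U$ be a $\Delta$-near-clique. After deleting at most $2\Delta$ vertices, $U$ is empty or contained in a lens. Moreover, $|U|\le\omega+\nu(U)+2\Delta$.*

*Proof.* We may assume $|U|>2\Delta$, so that $G[U]$ has an edge. Let $pq$ be a longest one. Delete the at most $2\Delta$ vertices that are far from $p$ or from $q$. The remaining set $U'$ lies in $L(p,q)$ by the choice of $pq$. By Lemma 3 and König's theorem, $U'$ contains a clique of $G$ of size $|U'|-\nu(U')\ge|U|-2\Delta-\nu(U)$. ∎

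A *pairing* $M$ is a matching of $H$. Its *classes* are its pairs together with the unmatched vertices, taken as singletons. Let $M[U]$ be the set of pairs contained in $U$. Then
$$\operatorname{cl}_M(U):=|U|-|M[U]|$$
is the number of classes that meet $U$. It is monotone in $U$. A clique contains at most one vertex of each class.

A pairing is *induced* if any two vertices from different pairs are close. It has *rank at most $D$* if it can be partitioned into at most $D$ induced pairings.

**Concentration bounds.** We use the following two results.

**Theorem 5** (Bounded differences [14])**.** *Let $Y$ be a function of $N$ independent random variables, such that changing one of them changes $Y$ by at most $s$. Then $\mathbb P(Y>\mathbb EY+t)\le\exp(-2t^2/(Ns^2))$ for $t>0$.*

**Theorem 6** (Algorithmic Local Lemma [15])**.** *Consider finitely many events, each determined by a subset of a finite family of independent random variables. Suppose each event has probability at most $p$ and shares variables with at most $d\ge1$ others, where $ep(d+1)\le1$. Then some outcome avoids all events. Repeatedly resampling the variables of an occurring event finds such an outcome, and the expected number of resamplings is at most the number of events.*

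## 3 Near-Cliques of Unit Disk Graphs

In this section $n=|V|$. Our aim is a pairing in which no near-clique meets many more than $\omega$ classes. We begin with the geometric fact that makes the partners of a vertex interchangeable.

**Lemma 7.** *Let $a_1,\dots,a_k$ be points. Let $Z_i$ be the set of points that are far from $a_i$ and close to $a_j$ for all $j\ne i$. Suppose that $b_i,b_i'\in Z_i$ for every $i$. Then for every point $u$ there are at most three indices $i$ such that $u$ is far from $b_i$ and close to $b_i'$.*

*Proof.* Assume $k\ge4$. The sets $Z_i$ are pairwise disjoint. They are non-empty, so the points $a_i$ are distinct. We use the following elementary fact.

> $(\ast)$ A circle of radius $1$ meets a closed unit disk with a different centre in a possibly empty arc of length less than $\pi$.

We first show that $Z_i$ is path-connected. Take distinct $b,b'\in Z_i$. They lie in two different unit disks, so $|b-b'|<2$. Choose coordinates in which the line $bb'$ is horizontal and $a_i$ is on or above it. Let $c$ be the point above the line at distance $1$ from both $b$ and $b'$. Let $\gamma$ be the shorter arc from $b$ to $b'$ on the unit circle around $c$. By $(\ast)$, every unit disk containing $b$ and $b'$ contains $\gamma$. So $\gamma\subseteq D(a_j)$ for all $j\ne i$.

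Suppose that some point of $\gamma$ is close to $a_i$. Both ends of $\gamma$ are far from $a_i$, so the point $x\in\gamma$ nearest to $a_i$ is not an end. Also $a_i\ne c$, because $c$ is close to $b$. Hence $a_i$ lies on the ray from $c$ through $x$. As $a_i$ is not below the line $bb'$, it lies in the triangle $bcb'$. The altitude from $c$ cuts this triangle into two right triangles with hypotenuse $1$. So $a_i$ is close to $b$ or to $b'$, a contradiction. Thus $\gamma\subseteq Z_i$.

Now let $\Sigma$ be the unit circle around $u$. If $u$ is far from $b_i$ and close to $b_i'$, then $\Sigma$ meets $Z_i$, by path-connectedness. Suppose this happens for four indices. After relabelling, we have points $z_i\in\Sigma\cap Z_i$ for $i=1,\dots,4$, in this cyclic order.

The set $\Sigma\cap D(a_1)$ contains $z_2,z_3,z_4$ but not $z_1$. By $(\ast)$, the arc from $z_2$ through $z_3$ to $z_4$ has length less than $\pi$. The same argument with $D(a_3)$ applies to the arc from $z_4$ through $z_1$ to $z_2$. These two arcs cover $\Sigma$, which is impossible. ∎

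Given a pairing $M$, call a vertex of $U$ *loose in $U$* if it is far from some vertex of $U$ and its partner exists and lies outside $U$. The next lemma adds almost all of these partners to a near-clique.

**Lemma 8.** *For all $\delta\in(0,1)$ and $\Delta,D\ge1$ there is an integer $\Delta'\ge\Delta$ with the following property. Let $M$ have rank at most $D$, let $U$ be a $\Delta$-near-clique, and let $X$ be its set of loose vertices. Then there is a $\Delta'$-near-clique $U'\supseteq U$ with $|U'|\ge|U|+|X|-\delta n$.*

*Proof.* For $a\in X$, let $b(a)\notin U$ be its partner, and choose a vertex $b'(a)\in U$ that is far from $a$. Let $B=\{b(a):a\in X\}$, so that $|B|=|X|$.

Draw an arc from $a\in X$ to $a'\in X\setminus\{a\}$ whenever $b'(a)$ is far from $a'$. All out-degrees are less than $\Delta$. So every subgraph of the underlying graph has average degree less than $2\Delta$, and $X$ can be partitioned into $2\Delta$ sets that span no arc. Refine this partition according to which of the $D$ induced pairings contains $\{a,b(a)\}$. We obtain at most $g:=2\Delta D$ groups.

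Within a group, both $b(a)$ and $b'(a)$ are far from $a$ and close to every other member. So Lemma 7 applies to each group, and the vertices $b'(a)$ of a group are distinct. Summing over the groups gives
$$\operatorname{far}(u,B)\le g\,(\operatorname{far}(u,U)+3)\qquad\text{for every vertex }u. \tag{1}$$

Put $\Delta_1=g(\Delta+3)$. By (1), there are at most $\Delta_1n$ far pairs between $U$ and $B$. Hence at most $\delta n$ vertices $u\in B$ satisfy $\operatorname{far}(u,U)>\Delta_1/\delta$. Let $U'$ consist of $U$ and all other vertices of $B$.

Every $u\in U'$ satisfies $\operatorname{far}(u,U)\le\Delta_1/\delta$. Applying (1) again,
$$\operatorname{far}(u,U')\le\operatorname{far}(u,U)+\operatorname{far}(u,B)\le(g+1)(\Delta_1/\delta+3).$$
Let $\Delta'$ be the ceiling of this bound. ∎

Once a near-clique has few loose vertices, we can rematch it without much damage to the rest of the pairing.

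**Lemma 9.** *For all $\delta\in(0,1)$ and $\Delta,D\ge1$ there is an integer $D'\ge D$ with the following property. Let $M$ have rank at most $D$, and let $U$ be a $\Delta$-near-clique with*
$$\operatorname{cl}_M(U)>\omega+3\delta n+D'.$$
*Then there is a pairing $M^*$ of rank at most $D'$ with $|M^*|>|M|+\delta n$.*

*Proof.* Starting from $U$, apply Lemma 8 as long as the current set has more than $2\delta n$ loose vertices. Each application adds more than $\delta n$ vertices, so there are fewer than $1/\delta$ applications. We end with a $\Delta^*$-near-clique $W\supseteq U$ that has at most $2\delta n$ loose vertices. Here $\Delta^*$ can be chosen to depend only on $\delta,\Delta,D$. Set $D'=D+2\Delta^*$.

Let $N$ be a maximum matching of $H[W]$. Lemma 4 and $\operatorname{cl}_M(W)\ge\operatorname{cl}_M(U)$ give
$$|N|\ge|W|-\omega-2\Delta^*=|M[W]|+\operatorname{cl}_M(W)-\omega-2\Delta^*>|M[W]|+3\delta n.$$

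Let $M^*$ consist of $N$ and all pairs of $M$ that share no vertex with $N$. Every vertex covered by $N$ is far from some vertex of $W$. So a discarded pair of $M$ either belongs to $M[W]$ or contains a vertex that is loose in $W$. Therefore
$$|M^*|\ge|M|-|M[W]|-2\delta n+|N|>|M|+\delta n.$$

Each pair of $N$ is joined by edges of $H$ to at most $2\Delta^*-2$ other pairs of $N$. A greedy partition shows that $N$ has rank at most $2\Delta^*$. Hence $M^*$ has rank at most $D'$. ∎

**Theorem 10** (Pairing theorem)**.** *For all $\delta\in(0,1)$ and $\Delta\ge1$ there is a constant $C$ such that every unit disk graph on $n$ vertices has a pairing $M$ with*
$$\operatorname{cl}_M(U)\le\omega+\delta n+C\qquad\text{for every $\Delta$-near-clique }U.$$
*For fixed $\delta$ and $\Delta$, such a pairing can be computed in polynomial time.*

*Proof.* Let $D_0=1$, and let $D_{t+1}$ be the constant $D'$ of Lemma 9 for the parameters $\delta/3,\Delta,D_t$. Start with $M_0=\emptyset$.

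Suppose $M_t$ has rank at most $D_t$. If $\operatorname{cl}_{M_t}(U)\le\omega+\delta n+D_{t+1}$ for all $\Delta$-near-cliques $U$, stop. Otherwise Lemma 9 gives a pairing $M_{t+1}$ of rank at most $D_{t+1}$ with $|M_{t+1}|>|M_t|+\delta n/3$.

A pairing has at most $n/2$ pairs, so we stop at some $t\le2/\delta$. Take $C=D_{\lceil2/\delta\rceil+1}$. The algorithmic statement is proved in Appendix A. ∎

## 4 Splitting the Clique Number

The error in Theorem 10 is proportional to $n$, so the theorem is useful only in regions of bounded size. In this section we combine the pairings of such regions and then sample their classes.

### 4.1 Covering the Cliques

The following is the argument of Kleitman and Winston [12].

**Lemma 11.** *For every window $Q$ and every $\Delta\ge1$ there is a family of at most $(e\Delta)^{16\omega/\Delta}$ $\Delta$-near-cliques in $Q$ with the following property. For every clique $K$ in $Q$, some member $U$ of the family satisfies $|K\setminus U|\le16\omega/\Delta$.*

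*Proof.* Given $K$, start with $U=V\cap Q$ and $T=\emptyset$. While some $v\in U$ has $\operatorname{far}(v,U)>\Delta$, take the first such $v$ and remove it from $U$. If $v\in K$, also add $v$ to $T$ and remove from $U$ all vertices far from $v$.

At the end $U$ is a $\Delta$-near-clique and $K\subseteq T\cup U$. Each addition to $T$ removes more than $\Delta$ vertices, so $|T|\le16\omega/\Delta$. Running the procedure on $T$ in place of $K$ performs the same steps, so $T$ determines $U$. The number of possible sets $T$ is at most $\sum_{i\le16\omega/\Delta}\binom{16\omega}{i}\le(e\Delta)^{16\omega/\Delta}$. ∎

### 4.2 A Pairing for the Whole Plane

An *experiment* consists of finitely many independent random variables, each placed at a point of the plane, and a *state* for each vertex. For an integer $s\ge1$, the experiment is *$s$-local* if:

1. the state of $v$ is a function of the variables within distance $s$ of $v$;
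2. changing the value of one variable changes the states of at most $s$ vertices;
3. every window contains at most $s\omega$ variables.

**Lemma 12.** *Consider an $s$-local experiment.*

*(a) Let $W$ be a set of vertices in an axis-parallel square of side $2$. Let $Y$ count the vertices $v\in W$ whose state lies in a prescribed set, which may depend on $v$. Then $\mathbb P(Y>\mathbb EY+\varepsilon\omega)\le e^{-c\omega}$, where $c>0$ depends only on $s$ and $\varepsilon>0$.*

*(b) For each window $Q$ that contains a vertex, let $B_Q$ be an event determined by the states of the vertices within distance $1$ of $Q$. Suppose $\mathbb P(B_Q)\le e^{-c\omega}$ for all $Q$, where $c>0$, and that $\omega$ is large enough in terms of $s$ and $c$. Then some outcome avoids all $B_Q$. It can be found efficiently if the variables can be sampled and the events tested efficiently.*

*Proof.* (a) The variables that affect $Y$ lie in $(s+2)^2$ windows, so there are at most $(s+2)^2s\omega$ of them. Each changes $Y$ by at most $s$. Apply Theorem 5.

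(b) Two events can share a variable only if their windows are within distance $2s+2$. So Theorem 6 applies with $d=(4s+9)^2$. ∎

We now average the pairings of shifted grids. To turn the average into a single pairing, we merge matchings along short alternating paths, an idea also used in dependent rounding [4]. It is essential that $s$ in the next lemma does not depend on $\Delta$.

**Lemma 13.** *For every $\varepsilon\in(0,1)$ there is an $s$ such that the following holds for every $\Delta$, provided that $\omega$ is large enough in terms of $\varepsilon$ and $\Delta$. There is an $s$-local experiment in which the state of a vertex is its class in a random pairing $M$, partners are at distance at most $s$, and*
$$\mathbb E\operatorname{cl}_M(U)\le(1+\varepsilon)\omega\qquad\text{for every $\Delta$-near-clique $U$ contained in a window.} \tag{2}$$
*The experiment can be set up and sampled efficiently.*

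*Proof.* Let $k=2^h$ be the least power of two with $k\ge42/\varepsilon$, and consider the $k$ grids. A tile contains at most $16k^2\omega$ vertices. Apply Theorem 10 with $\delta=1/(16k^3)$ to the vertices of each tile. Let $M_j$ be the union of the resulting pairings over the tiles of grid $j$.

Let $U$ be a $\Delta$-near-clique in a window. For all but at most two values of $j$, the window lies within a tile, and then $\operatorname{cl}_{M_j}(U)\le\omega+\omega/k+C$. For the other values, $\operatorname{cl}_{M_j}(U)\le16\omega$. Hence
$$\frac1k\sum_j\operatorname{cl}_{M_j}(U)\le\omega+\frac{33\omega}{k}+C. \tag{3}$$

*Merging two pairings.* Put $\gamma=1/(hk)$ and fix an integer $r$ with $2(1-\gamma/4)^r\le\gamma/2$. Given pairings $M'$ and $M''$, the graph $M'\cup M''$ is a disjoint union of paths and cycles. Mark each vertex independently with probability $\gamma/4$ and delete the marked vertices. Then discard all components with more than $2r+2$ vertices. Each remaining component keeps either its pairs from $M'$ or its pairs from $M''$, according to a fair coin tossed by its first vertex. The result is a pairing.

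Let $e\in M'\cup M''$. An end of $e$ is marked with probability at most $\gamma/2$. If $e$ lies in a discarded component, then the next $r$ vertices on one of its two sides are all unmarked. This has probability at most $\gamma/2$. So $e$ belongs to the result with probability at least
$$(1-\gamma)\cdot\tfrac12\bigl(\mathbf 1[e\in M']+\mathbf 1[e\in M'']\bigr).$$

*Merging all pairings.* Place $M_0,\dots,M_{k-1}$ at the leaves of a complete binary tree of height $h$. Merge upwards, with fresh marks and coins at every node, and let $M$ be the pairing at the root. Since $(1-\gamma)^h\ge1-1/k$, induction on the height gives
$$\mathbb P(e\in M)\ge\Bigl(1-\frac1k\Bigr)\cdot\frac{|\{j:e\in M_j\}|}{k}.$$
Sum this over the far pairs $e\subseteq U$. Using $|M_j[U]|\le8\omega$ and (3), we obtain
$$\mathbb E\operatorname{cl}_M(U)\le\omega+41\omega/k+C.$$
This proves (2) when $\omega\ge kC$.

*Locality.* All marks and coins of a vertex form one variable, placed at that vertex. The graph $F=\bigcup_jM_j$ has maximum degree at most $k$, and its edges have length at most $3k$. One merge looks at most $2r+2$ steps along $F$. So the class of $v$ in $M$ is a function of the variables within $h(2r+2)$ steps of $v$ in $F$. Conditions 1–3 follow with $s$ depending only on $k$. ∎

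### 4.3 Sampling the Classes

**Proposition 14.** *For all $\varepsilon\in(0,1)$ and $s$ there are $\Delta$ and $c>0$ with the following property. Consider an $s$-local experiment that produces a pairing $M$ and a union $S$ of its classes. Suppose that:*

- *the state of a vertex determines its class and whether it belongs to $S$;*
- *$M$ satisfies (2);*
- *conditioned on $M$, each class is contained in $S$ with probability $p$.*

*Then every window $Q$ satisfies $\mathbb P\bigl(\omega(S\cap Q)>(p+3\varepsilon)\omega\bigr)\le e^{-c\omega}$.*

*Proof.* Let $c_0$ be the constant of Lemma 12(a) for $s$ and $\varepsilon$. Choose $\Delta$ so large that $16/\Delta\le\varepsilon$ and $16\ln(e\Delta)/\Delta\le c_0/2$.

For a member $U$ of the family in Lemma 11, let $Y_U$ be the number of classes that meet $U$ and are contained in $S$. Then
$$\mathbb EY_U=p\,\mathbb E\operatorname{cl}_M(U)\le(p+\varepsilon)\omega.$$
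Equivalently, $Y_U$ counts the vertices of $U\cap S$ that are not paired with an earlier vertex of $U$. So Lemma 12(a) applies to it. The family has at most $e^{c_0\omega/2}$ members. By a union bound, with probability at least $1-e^{-c_0\omega/2}$ all of them satisfy $Y_U\le(p+2\varepsilon)\omega$.

Assume this event, and let $K\subseteq S\cap Q$ be a clique. Choose $U$ with $|K\setminus U|\le\varepsilon\omega$. The vertices of $K\cap U$ lie in distinct classes, all counted by $Y_U$. Hence $|K|\le(p+3\varepsilon)\omega$. ∎

**Theorem 15** (Splitting theorem)**.** *For every integer $m\ge1$ and every $\varepsilon\in(0,1)$ there is an $\omega_0$ such that every unit disk graph with $\omega\ge\omega_0$ has a partition $V=V_0\cup\dots\cup V_{m-1}$ with*
$$\omega(V_i)\le(1/m+\varepsilon)\,\omega\qquad\text{for all }i.$$
*The partition can be found efficiently.*

*Proof.* Take the experiment of Lemma 13 with parameter $\varepsilon/3$, leaving $\Delta$ open for now. Add at each vertex an independent uniform label from $\{0,\dots,m-1\}$. Put a class into $V_i$ if its first vertex has label $i$. The state of a vertex is its class together with its part.

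This experiment is $s'$-local for some $s'$ that depends only on $\varepsilon$. Now take $\Delta$ and $c$ from Proposition 14 for $\varepsilon/3$ and $s'$. Let $\omega$ be large enough for Lemma 13 with this $\Delta$.

Let $B_Q$ be the event that $\omega(V_i\cap Q)>(1/m+\varepsilon)\omega$ for some $i$. It can be tested by Lemma 3. Proposition 14 with $p=1/m$ gives $\mathbb P(B_Q)\le me^{-c\omega}\le e^{-c\omega/2}$ for large $\omega$. By Lemma 12(b) we can avoid all $B_Q$. This suffices because every clique lies in a window. ∎

## 5 Colouring Unit Disk Graphs

### 5.1 Upper Bound on the Chromatic Number

**Theorem 16** (Chromatic upper bound)**.** *For every $\varepsilon\in(0,1)$ there is a constant $C_\varepsilon$ such that every unit disk graph can be coloured efficiently with at most $(\beta+\varepsilon)\,\omega+C_\varepsilon$ colours.*

*Proof.* Let $m=\lceil5/\varepsilon\rceil$, and take $\omega_0$ from Theorem 15 for $m$ parts and error $1/m^2$. If $\omega<\omega_0$, Observation 1 gives the claim with $C_\varepsilon=3\omega_0$. Otherwise, take a partition with $\omega(V_i)\le(1/m+1/m^2)\omega$ for all $i$.

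Let $w=\sqrt3/(2m)$, and write $y(v)$ for the second coordinate of $v$. For $t\in\mathbb Z$ define
$$T_t=\{v\in V_{t\bmod m}:\ tw\le y(v)<(t+m)w\}.$$
For each vertex, the condition on $y(v)$ holds for exactly $m$ consecutive integers $t$. So the sets $T_t$ partition $V$. Each $T_t$ lies in a strip of height $\sqrt3/2$. By Lemma 2 it can be coloured with at most $(1/m+1/m^2)\omega$ colours.

Put $N=m+\lceil1/w\rceil\le\beta m+1$. If $t'\ge t+N$, then the heights of vertices in $T_t$ and $T_{t'}$ differ by more than $(N-m)w\ge1$. We may therefore take $N$ disjoint palettes and colour $T_t$ from palette $t\bmod N$. The number of colours is at most
$$(\beta m+1)\Bigl(\frac1m+\frac1{m^2}\Bigr)\omega=\Bigl(\beta+\frac1m\Bigr)\Bigl(1+\frac1m\Bigr)\omega\le(\beta+\varepsilon)\,\omega.\qquad∎$$

Using Theorem 16 for large $\omega$ and the bound $3\omega-2$ for the finitely many other values gives the following.

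**Corollary 17.** *There is a constant $c<3$ such that $\chi(G)\le c\,\omega(G)$ for all unit disk graphs $G$.*

### 5.2 An Approximation Ratio below Two

**Theorem 18.** *There is a constant $C$ such that every unit disk graph can be coloured efficiently with at most $1.978\,\chi_f(G)+C$ colours.*

*Proof.* Set $t=0.81$, $q=e^{-t}$, $k=10^5$ and $\eta=1/k$. Fix a rational number $p$ with $q^2-\eta\le p<q^2$. By Observation 1 we may assume that $\omega$ exceeds any given constant.

*Sampling colour classes.* This step follows [6]. Consider the $k$ grids, ignoring tiles whose interior contains no vertex. An independent set in a tile has at most $16k^2$ vertices. So the fractional chromatic number of each interior is given by a linear program of polynomial size. Let $\lambda$ be the maximum of these numbers and of $\omega$. Then
$$\omega\le\lambda\le\chi_f(G)\le3\omega.$$

Subsets of independent sets are independent, so we may require the optimal fractional colourings to cover each vertex with weight exactly $1$. Divide the weights by $\lambda$ and give the remaining mass to the empty set. For each interior, we obtain a random independent set that contains each of its vertices with probability exactly $1/\lambda$.

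For each grid, perform $r=\lceil t\lambda/k\rceil$ rounds. In a round, draw such a set independently in every interior of that grid. The union of these sets is independent and receives a new colour. This uses $kr\le t\lambda+k$ colours. Let $R$ be the set of vertices that are never covered.

Each vertex lies in an interior in at least $k-2$ grids. Therefore
$$\mathbb P(v\in R)\le(1-1/\lambda)^{(k-2)r}\le e^{-t(1-2\eta)}\le q+2\eta.$$
A set $A$ of one or two vertices is hit in a given round with probability at most $2/\lambda$. Since $(1-2/\lambda)^{t\lambda+k}\to q^2$ as $\lambda\to\infty$, for large $\omega$ we have
$$\pi(A):=\mathbb P(A\subseteq R)\ge(1-2/\lambda)^{kr}\ge p.$$

*Dividing the uncovered vertices.* Independently, draw the pairing $M$ of Lemma 13 with parameter $\eta$, leaving $\Delta$ open for now. For every set $A$ of one or two vertices, toss a coin that succeeds with probability $p/\pi(A)$. The number $\pi(A)$ is a product over the rounds and can be computed exactly.

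Let $S$ be the union of those classes $A$ of $M$ for which $A\subseteq R$ and the coin of $A$ succeeds. Conditioned on $M$, each class is contained in $S$ with probability exactly $p$. As $S\subseteq R$, every vertex satisfies
$$\mathbb P(v\in R\setminus S)\le q+2\eta-p\le q-q^2+3\eta. \tag{4}$$

*Locality.* The state of a vertex consists of its class and its membership in $R$ and in $S$. Place each drawn independent set at the lower left corner of its tile. The coins of all sets with first vertex $v$ form one variable, placed at $v$. Let $s$ be the constant of Lemma 13. We check conditions 1–3.

1. The state of $v$ depends only on variables within distance $s+3k$ of $v$.
2. Changing one independent set changes $R$ in at most $32k^2$ vertices, and so changes at most $64k^2$ states. Changing a variable of $M$ changes at most $s$ states. Changing a coin variable changes at most two.
3. A window contains at most one tile corner, which carries $r\le3\omega$ variables. It contains at most $(s+16)\omega$ other variables.

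So the experiment is $s'$-local for some $s'$ independent of $\Delta$. Take $\Delta$ from Proposition 14 for $\eta$ and $s'$.

Let $B_Q$ be the event that $\omega(S\cap Q)>(p+3\eta)\omega$, or that some vertex $v$ in the window $Q$ has
$$|\Gamma(v)\cap(R\setminus S)|>\bigl(3(q-q^2)+10\eta\bigr)\omega.$$
Proposition 14 bounds the probability of the first possibility. For the second, (4) and $|\Gamma(v)|\le3\omega$ bound the expectation by $(3(q-q^2)+9\eta)\omega$. We apply Lemma 12(a) and a union bound over the at most $16\omega$ vertices of $Q$. Altogether $\mathbb P(B_Q)\le e^{-c\omega}$ for some constant $c>0$ and large $\omega$. By Lemma 12(b), we can efficiently find an outcome that avoids all $B_Q$.

*Counting the colours.* Colour $S$ by Theorem 16, using at most $(\beta+\eta)(p+3\eta)\omega+O(1)$ new colours. Colour $R\setminus S$ by Observation 1, using at most $(3(q-q^2)+10\eta)\omega+1$ further colours. Since $\omega\le\lambda\le\chi_f(G)$, the total is at most
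$$\bigl(t+\beta q^2+3(q-q^2)+20\eta\bigr)\chi_f(G)+O(1).$$
Finally, $t+\beta q^2+3(q-q^2)<1.9773$ and $20\eta=0.0002$. ∎

It remains to remove the additive constant. For bounded clique number, dynamic programming on strips gives $2\chi(G)$ colours [6]. We save one colour by letting the strips overlap, a device that [6] uses for unit square graphs.

**Lemma 19.** *For every fixed $\omega_0$, a non-empty unit disk graph with $\omega\le\omega_0$ can be coloured in polynomial time with at most $2\chi(G)-1$ colours.*

*Proof.* Let $Y_i=\{v\in V:i\le y(v)<i+1\}$. Every edge lies within one of these sets or joins two consecutive ones. Let $G_i=G[Y_{2i-1}\cup Y_{2i}\cup Y_{2i+1}]$.

When the vertices of $G_i$ are listed by $x$-coordinate, adjacent vertices are fewer than $36\omega_0$ positions apart. Also $\chi(G_i)\le3\omega_0$. So dynamic programming colours $G_i$ optimally in polynomial time.

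Let $\ell=\max_i\chi(G_i)\le\chi(G)$. Let $c_i$ be a proper colouring of $G_i$ with colours $\{0,1,\dots,\ell-1\}$ if $i$ is even, and $\{0,-1,\dots,-(\ell-1)\}$ if $i$ is odd. Give each $v\in Y_{2i}$ the colour $c_i(v)$. Give each $v\in Y_{2i+1}$ the colour $c_{i+1}(v)$ if this is non-zero, and the colour $c_i(v)$ otherwise. This uses at most $2\ell-1$ colours.

Consider an edge within $Y_{2i}\cup Y_{2i+1}$. Either both ends take their colours from the same proper colouring, or one end uses $c_i$ and the other a non-zero colour of $c_{i+1}$. In both cases the colours differ.

Now consider an edge $uv$ with $u\in Y_{2i+1}$ and $v\in Y_{2i+2}$. If $c_{i+1}(u)\ne0$, both ends use $c_{i+1}$. Otherwise $c_{i+1}(v)\ne0$, so the colour of $v$ lies outside the palette of $c_i$, which $u$ uses. ∎

**Theorem 20** (Approximation algorithm)**.** *There is a constant $\delta_0>0$ such that every unit disk graph can be coloured efficiently with at most $(2-\delta_0)\chi(G)$ colours.*

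*Proof.* Let $C\ge1$ be the constant of Theorem 18. If $\omega\ge100C$, that theorem uses at most $1.988\,\chi(G)$ colours. Otherwise $\chi(G)<300C$, and Lemma 19 uses at most $(2-1/(300C))\chi(G)$ colours. ∎

## 6 Conclusion

The clique number of a unit disk graph can be divided almost evenly among any fixed number of parts. As a result, the constant $3$ in the bound of Peeters drops asymptotically to $1+2/\sqrt3$, and colouring admits an approximation ratio below $2$. Several questions remain.

- What is the largest asymptotic value of $\chi/\omega$? It now lies between $3/2$ and $1+2/\sqrt3$. Any smaller upper bound would also improve the fractional bound of [8].
- How small can the error in Theorem 15 be? Is it $O(\omega^{1-c})$ for some $c>0$?
- Does the splitting theorem hold for disks of arbitrary radii? Lemmas 3 and 7 both use equal radii.

## A Appendix: Computing the Pairing

We prove the algorithmic statement of Theorem 10. The proofs of Lemmas 8 and 9 are polynomial-time constructions, provided that we store each pairing with its partition into induced pairings. It remains to find a violating near-clique, and an approximate search is enough.

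Assume that $\delta$ is rational. Put $\gamma=\delta/4$ and $\widehat\Delta=\lceil\Delta/\gamma\rceil$. Let $e(U)$ be the number of far pairs in $U$. For the current pairing $M$, define
$$\Phi(U)=\operatorname{cl}_M(U)-e(U)/\widehat\Delta.$$

Let $L$ be a lens, and let $X,Y$ be a bipartition of $H[L]$. Build a network with arcs of capacity $1$ from a source to each vertex of $X$, and from each vertex of $Y$ to a sink. For each far pair $a\in X$, $b\in Y$, add an arc from $a$ to $b$ of capacity $1/\widehat\Delta+\mathbf 1[ab\in M]$.

For $U\subseteq L$, the cut whose source side consists of the source and $(U\cap X)\cup(Y\setminus U)$ has capacity $|L|-\Phi(U)$. Every cut has this form. So one minimum cut computation per lens finds a set $U^*$ that maximises $\Phi$ among the empty set and all subsets of lenses.

The set $U^*$ is a $\widehat\Delta$-near-clique, since deleting a vertex $u$ with $\operatorname{far}(u,U^*)>\widehat\Delta$ would increase $\Phi$.

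Now let $U$ be any $\Delta$-near-clique. By Lemma 4 it has a subset $U'$ that is empty or lies in a lens, with $|U\setminus U'|\le2\Delta$. Since $e(U')\le\Delta n/2$, we obtain
$$\operatorname{cl}_M(U)\le\Phi(U')+\gamma n+2\Delta\le\operatorname{cl}_M(U^*)+\gamma n+2\Delta.$$

Run the iteration in the proof of Theorem 10 with parameters $3\gamma$ and $\widehat\Delta$, testing only the set $U^*$ in each step. It stops after a bounded number of steps with $\operatorname{cl}_M(U^*)\le\omega+3\gamma n+C'$, where $C'$ depends only on $\delta$ and $\Delta$. Every $\Delta$-near-clique $U$ then satisfies
$$\operatorname{cl}_M(U)\le\omega+\delta n+C'+2\Delta.\qquad∎$$
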